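\documentclass[11pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{thSK}{Theorem SK}
\newtheorem*{thEY}{Theorem EY}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thDKS}{Theorem DKS}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
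\newcommand{\cI}{\mathcal{I}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[The Solovay--Kitaev exponent]{The Solovay--Kitaev exponent of an arbitrary gate set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every finite symmetric set generating a dense subgroup of $\SU(2)$ there is a sequence of accuracies $\ve\to0$ along which the words of length $(\log 1/\ve)^{1+o(1)}$ are $\ve$-dense. The exponent $1$ is best possible, and nothing is assumed about the entries of the generators. For all $\ve$ we obtain the exponent $1.0917$, improving Yehuda's $1.1374\dots$. We also lower Kuperberg's word-length exponent $1.4404\dots$ in every $\SU(d)$.
\end{abstract}

\maketitle

\section{Introduction}

A basic approximation problem in a compact group asks how quickly the words in a few given elements become dense. We study it in
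$$
G=\SU(d)\qquad(d\ge2),
$$
with distances measured in the operator norm $\|\cdot\|$. In this setting the given elements are the gates of a quantum computer, and the length of a word is the size of a circuit.

By a \emph{gate set} we mean a finite set $\cA=\cA^{-1}\subset G$ that generates a dense subgroup $\Gamma$. For $\gamma\in\Gamma$ let $\ell(\gamma)$ be the length of the shortest word in $\cA$ equal to $\gamma$. For $0<\ve<1$ put
$$
L(\ve)=\max_{g\in G}\ \min\{\ell(\gamma):\gamma\in\Gamma,\ \|g-\gamma\|\le\ve\}.
$$
The number of words grows at most exponentially with their length. Comparing volumes therefore gives
\begin{equation}\label{eq:volume}
L(\ve)\gg\log(1/\ve).
\end{equation}
In the other direction there is the theorem of Solovay and Kitaev \cite{Kit}, see also \cite{DN,KSV,NC}.

\begin{thSK}
There is an absolute constant $\lambda$ such that for every gate set
\begin{equation}\label{eq:SK}
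L(\ve)\ll_{\cA}(\log 1/\ve)^{\lambda}\qquad(0<\ve\le\tfrac12).
\end{equation}
\end{thSK}

Our first result shows that in $\SU(2)$ every gate set attains the exponent in \eqref{eq:volume} along a sequence of accuracies. The second improves the known values of $\lambda$ in \eqref{eq:SK}. Below $\varphi=(1+\sqrt5)/2$, so that $\log_\varphi2=1.4404\dots$.

\begin{theorem}[\textsc{Exponent one along a sequence}]\label{thm:one}
For every gate set in $\SU(2)$,
$$
\liminf_{\ve\to0}\ \frac{\log L(\ve)}{\log\log(1/\ve)}=1 .
$$
\end{theorem}

\begin{theorem}[\textsc{A bound at every accuracy}]\label{thm:all}
For every gate set in $\SU(2)$, the bound \eqref{eq:SK} holds with $\lambda=1.0917$. For every gate set in $\SU(d)$ with $d\ge3$, it holds with any
$$
\lambda>\log_\varphi2-\frac{\log_\varphi2-1}{d^2-d+1}\,.
$$
\end{theorem}

For example, one may take $\lambda=1.3776$ in $\SU(3)$.

Both theorems rest on a separation estimate for words, obtained in \S\ref{sec:sep}. Theorem~\ref{thm:all} is proved in \S\ref{sec:all}. A further covering argument is developed for $d=2$ in \S\ref{sec:cover}, and Theorem~\ref{thm:one} is proved in \S\ref{sec:one}.

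\subsection{Earlier results and comparison}

The question behind this paper is raised by Nielsen and Chuang \cite[\S4.5.3 and Appendix~3]{NC}.

\smallskip
\noindent\textbf{Problem 1:} Determine the best exponent in Theorem~SK. In particular, does every gate set attain the exponent $1$ of \eqref{eq:volume}?
\smallskip

For special gate sets the answer is known. Harrow, Recht and Chuang \cite{HRC} showed that $L(\ve)\ll\log(1/\ve)$ whenever $\cA$ has a spectral gap on $L^2(G)$. Bourgain and Gamburd \cite{BG08,BG12} proved such a gap when the gates have algebraic entries, and Benoist and de~Saxc\'e \cite{BdS} extended this to all compact simple Lie groups. These proofs use algebraicity to keep distinct words of length $n$ at distance at least $e^{-O(n)}$. No such separation holds for general gates. Whether they all have a spectral gap is a well-known open question, see \cite{GJS}.

For general gate sets, the bounds have come from commutators. The usual algorithm gives $\lambda\approx3.97$ \cite{DN}, and the version in \cite{KSV} gives every $\lambda>3$. Kuperberg \cite{Kup} reached every $\lambda>\log_\varphi2$, using the short higher commutators of Elkasapy and Thom \cite{ET} and Elkasapy \cite{El}. Recently Yehuda \cite{Yeh} found better words for $\SU(2)$, with which Kuperberg's method gives every $\lambda>1.1374\dots$. As far as we know, these were the best exponents available for arbitrary gate sets, even along a sequence of $\ve$.

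Theorem~\ref{thm:one} answers Problem~1 for $\SU(2)$ when the exponent is understood as a lower limit. It rules out a gate set with $L(\ve)\ge(\log1/\ve)^{1+\eta}$ for all small $\ve$. We do not solve the problem for the upper limit, where Theorem~\ref{thm:all} is the best we can prove. Our results concern word length only. The constructions in \cite{Kup,Yeh} run in time polynomial in $\log(1/\ve)$, and we make no such claim for ours.

\subsection{Remarks on the method}

Kuperberg's work reduces Theorem~SK to finding, for each large $S$, one short word whose distance from the identity is about $e^{-S}$. The pigeonhole principle supplies a word of length $O(S)$ at distance at most $e^{-S}$. The difficulty is that this word may be far too close to the identity. Commutators give control of the distance, but their length is superlinear in $S$.

We combine the two constructions. In $\SU(2)$ we show that some word of length $n$ lies at a distance between $e^{-Cn^3}$ and $e^{-cn}$ from the identity, and we start the commutators from this word. The lower bound comes from Breuillard's uniform Tits alternative and an arithmetic Nullstellensatz. The idea of deriving a Diophantine inequality for arbitrary dense subgroups from these two tools is due to Breuillard \cite{Br08}. Here we need it with an explicit and small exponent.

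Theorem~\ref{thm:one} uses one more observation. A pigeonhole word that is too close to the identity is unusually short for its distance, so it makes the following scales cheap. If this happens persistently, then all large scales are cheap. If not, we find a scale at which rescaled copies of a separated set of words cover a ball with almost no waste. The argument needs a commutator exponent below $4/3$, which \cite{Yeh} provides for $d=2$.

\section{Notation and auxiliary results}\label{sec:aux}

The gate set $\cA$ is fixed from now on. Constants may depend on $d$ and $\cA$, and on the auxiliary words and the parameters $\kappa,\beta,\eta,\lambda$ once these have been fixed. We write
$$
N(S)=L(e^{-S})\qquad\text{and}\qquad v(g)=-\log\|g-I\|,
$$
and call $v(g)$ the \emph{depth} of $g$. Thus $v(I)=\infty$. A set is \emph{$\rho$-separated} if the distance between any two of its distinct points exceeds $\rho$.

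Let $\fg=\mathfrak{su}(d)$. Every $h\in G$ with $\|h-I\|\le1/d$ can be written as
\begin{equation}\label{eq:log}
h=e^X,\qquad X\in\fg,\qquad \|X\|=2\arcsin\big(\tfrac12\|h-I\|\big),
\end{equation}
and $X$ is a Lipschitz function of $h$.

\subsection{The second theorem through two invariants}\label{sec:inv}

Let $F_2$ be the free group on $\sa,\sbb$, and let $|\omega|$ be the length of $\omega\in F_2$. For $\omega\ne1$, $A\in\fg$ and $g\in G$ consider the Taylor series
$$
\omega(e^{\tau A},\,ge^{\tau A}g^{-1})=I+\sum_{j\ge1}\tau^j\Phi_j(A,g).
$$
Some $\Phi_j$ is not identically zero, because $\omega(\sa,\sbb\sa\sbb^{-1})\neq1$ and $G$ contains a free group of rank two. The least such $j$ is denoted by $r(\omega)$. It is the \emph{conjugate cancellation degree} of \cite{Kup}. With $r=r(\omega)$ we have
\begin{equation}\label{eq:taylor}
\omega(e^{\tau A},\,ge^{\tau A}g^{-1})=I+\tau^r\Phi_r(A,g)+O_\omega(\tau^{r+1})
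\qquad(\|A\|\le2,\ g\in G,\ 0\le\tau\le1).
\end{equation}
Our first invariant is
$$
\kappa_d=\max\Big\{1,\ \inf_{r(\omega)\ge2}\frac{\log|\omega|}{\log r(\omega)}\Big\}.
$$

\begin{thEY}
We have $\kappa_d\le\log_\varphi2$ for every $d$, and $\kappa_2\le1.13747$.
\end{thEY}

The first bound holds because the $k$th term of the lower central series of $F_2$ contains a nontrivial word of length $O(k^{\log_\varphi2})$ \cite{El}, and such a word has $r(\omega)\ge k$. The second is given by the words of Yehuda, see \cite[\S7]{Yeh}.

Our second invariant, $t(\Gamma)$, is the least $t$ with the following property. There are $p,q\in\Gamma$ generating a group that is not virtually solvable, and $Q\in\GL_d(\C)$, such that the entries of $QpQ^{-1}$ and $QqQ^{-1}$ generate a field of transcendence degree $t$ over $\Q$.

\begin{theorem}\label{thm:gen}
Let $t=t(\Gamma)$. Then $t\le d^2-d$, and \eqref{eq:SK} holds for every
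$$
\lambda>\frac{1+t\kappa_d}{1+t}\,.
$$
\end{theorem}

The right-hand side is non-decreasing in $t$ and in $\kappa_d$, and $(1+2\cdot1.13747)/3<1.0917$. Hence Theorem~\ref{thm:all} follows from Theorems~\ref{thm:gen} and~EY.

\subsection{Words with high cancellation}

The next lemma will absorb a constant factor that is lost each time a word is applied.

\begin{lemma}\label{lem:word}
For every $\kappa>\kappa_d$ there is $\omega\ne1$ with $r(\omega)\ge2$ and $2d|\omega|\le r(\omega)^\kappa$.
\end{lemma}

\begin{proof}
Choose $\omega_1$ with $r=r(\omega_1)\ge2$ and $l=|\omega_1|<r^\kappa$. Since $\Phi_1$ vanishes identically, both exponent sums of $\omega_1$ are zero. So $\omega_1\in[F_2,F_2]$ and $l\ge4$. Define
$$
\omega_{j+1}=\omega_1(\omega_j,\ \sa\omega_j\sa^{-1}).
$$
A nontrivial element of $[F_2,F_2]$ does not commute with $\sa$, so together with $\sa$ it freely generates a free group. By induction, every $\omega_j$ is a nontrivial element of $[F_2,F_2]$.

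By \eqref{eq:taylor} we have $r(\omega_{j+1})\ge r\cdot r(\omega_j)$, and hence $r(\omega_j)\ge r^j$. Also $|\omega_{j+1}|\le l(|\omega_j|+2)$. This gives $|\omega_{j+1}|+4\le l(|\omega_j|+4)$, and hence $|\omega_j|\le2l^j$. Take $\omega=\omega_j$ with $j$ large.
\end{proof}

\subsection{Uniform growth}

We recall Theorem~1.1 of \cite{Br08}, which is based on the height gap theorem \cite{Br11}. For the case of $\SL_2$ see also \cite{Br11b}.

\begin{thB}
There is $k_0=k_0(d)$ with the following property. If two elements of $\GL_d(\C)$ generate a group that is not virtually solvable, then some two words of length at most $k_0$ in them freely generate a free group.
\end{thB}

We also use a classical consequence of the theorems of Jordan, Mal'cev and Platonov, see \cite[Chapters~3 and~10]{Weh}. Every virtually solvable subgroup of $\GL_d(\C)$ has a triangularisable subgroup of index at most $k_1=k_1(d)$. That subgroup contains all $k_1!$-th powers and has derived length at most $d$. Fix a nontrivial element $\omega_0$ of the $d$th derived subgroup of $\langle\sa^{k_1!},\sbb^{k_1!}\rangle$. Then
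\begin{equation}\label{eq:law}
\omega_0(p,q)=I\qquad\text{whenever $\langle p,q\rangle\subset\GL_d(\C)$ is virtually solvable.}
\end{equation}

\subsection{The arithmetic Nullstellensatz}

The \emph{height} of an integer polynomial is the logarithm of the largest absolute value of its coefficients. The following is a weakened form of Theorem~1 of D'Andrea, Krick and Sombra \cite{DKS}.

\begin{thDKS}
Let $V\subset\C^k$ be a variety of pure dimension $t$ defined over $\Q$. Let $D\ge1$, and let $f_1,\dots,f_j$ with $j\le t+1$ be integer polynomials of degree and height at most $D$ without a common zero on $V$. Then there are a nonzero integer $\alpha$ and integer polynomials $g_1,\dots,g_j$, of degree and height $O_V(D^{t+1})$, such that
$$
g_1f_1+\dots+g_jf_j=\alpha\qquad\text{on }V.
$$
\end{thDKS}

\subsection{Products of conjugates}

The following lemma is a form of the basic move in Kuperberg's ``zigzag golf'' \cite{Kup}.

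\begin{lemma}\label{lem:stroke}
Let $h\in\Gamma$ with $\delta=\|h-I\|\le1/d$, let $y\in G$ with $\|y-I\|\le\delta$, and let $0<\rho<1$. Then there is $\gamma\in\Gamma$ with
$$
\|\gamma-y\|\ll_d\delta(\delta+\rho)\qquad\text{and}\qquad\ell(\gamma)\le(2d-2)\big(\ell(h)+2L(\rho)\big).
$$
\end{lemma}

\begin{proof}
Write $h=e^X$ and $y=e^Y$ as in \eqref{eq:log}, so that $\|Y\|\le\|X\|$. We claim that
\begin{equation}\label{eq:sumconj}
Y=\sum_{j=1}^{2d-2}(-1)^jg_jXg_j^{-1}\qquad\text{for some }g_j\in G.
\end{equation}
To prove this we may conjugate $X$ and $Y$ independently. So let $X=i\diag(x_1,\dots,x_d)$, where $x_1$ is the largest entry and $x_2$ the smallest. The trace is zero, so $x_1-x_2\ge\|X\|$.

Let $g$ be a rotation in the first two coordinates. Then $gXg^{-1}-X$ is supported on a $2\times2$ block and has trace zero. As the angle goes from $0$ to $\pi/2$, its norm passes continuously from $0$ to $x_1-x_2$. Hence every element of $\fg$ with eigenvalues $i\mu,-i\mu,0,\dots,0$, where $|\mu|\le\|X\|$, is a difference of two conjugates of $X$. A diagonal $Y=i\diag(\mu_1,\dots,\mu_d)$ is a sum of $d-1$ such elements, with $\mu=\mu_1,\dots,\mu_{d-1}$. This proves \eqref{eq:sumconj}.

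Now choose $\gamma_j\in\Gamma$ with $\|\gamma_j-g_j\|\le\rho$ and $\ell(\gamma_j)\le L(\rho)$, and put $\gamma=\prod_j\gamma_jh^{(-1)^j}\gamma_j^{-1}$. Then $\gamma=I+Y+O(\delta\rho+\delta^2)$, while $y=I+Y+O(\delta^2)$.
\end{proof}

\section{Separated sets of words}\label{sec:sep}

In this section we show that the words of length $n$ take exponentially many well-separated values. The quality of the separation depends on $t(\Gamma)$, so we first bound this number.

\subsection{Choosing a pair}

\begin{lemma}\label{lem:trdeg}
We have $t(\Gamma)\le d^2-d$.
\end{lemma}

\begin{proof}
Consider the pairs $(p,g)\in G^2$ such that $p$ has distinct eigenvalues and $q=gpg^{-1}$ has no zero off-diagonal entry in an eigenbasis of $p$. They form an open set. This set is non-empty: take $p$ diagonal and $g=e^{\tau Z}$, where $\tau>0$ is small and $Z\in\fg$ has no zero off-diagonal entry.

The condition $\omega_0(p,gpg^{-1})\ne I$ holds somewhere on $G^2$, so by analyticity it holds on a dense open set. Since $\Gamma$ is dense, some $(p,g)\in\Gamma^2$ satisfies all these conditions. By \eqref{eq:law}, the group $\langle p,q\rangle$ is not virtually solvable.

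Conjugate $(p,q)$ in $\GL_d(\C)$ so that $p$ is diagonal and $q_{12}=\dots=q_{1d}=1$. The entries of $p$ generate a field $k$ of transcendence degree at most $d-1$. Let $Y$ be the variety of matrices $y$ that have the same characteristic polynomial as $p$ and satisfy $y_{12}=\dots=y_{1d}=1$. It is defined over $k$ and contains $q$.

Conjugation by $\diag(1,z_2,\dots,z_d)$ gives an injective morphism from $(\C^*)^{d-1}\times Y$ to the conjugacy class of $p$, which has dimension $d^2-d$. Therefore $\dim Y\le(d-1)^2$, and
$$
t(\Gamma)\le(d-1)+(d-1)^2=d^2-d.\qedhere
$$
\end{proof}

\subsection{The separation estimate}

\begin{proposition}\label{prop:sep}
Let $t=t(\Gamma)$. For every sufficiently large integer $n$ there are an integer $\sigma(n)$ with
\begin{equation}\label{eq:sigma}
n\ll\sigma(n)\ll n^{t+1}
\end{equation}
and an $e^{-\sigma(n)}$-separated set $E(n)\subset\{\gamma\in\Gamma:\ell(\gamma)\le n\}$ with $\log\#E(n)\gg n$. Moreover, there is $\gamma_n\in\Gamma$ with
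\begin{equation}\label{eq:seed}
\ell(\gamma_n)\le2n\qquad\text{and}\qquad\sigma(n)-1\le v(\gamma_n)<\sigma(n).
\end{equation}
\end{proposition}

\begin{proof}
Let $p,q,Q$ be as in the definition of $t(\Gamma)$, and let $\xi=(QpQ^{-1},QqQ^{-1})$. Replacing inverses by adjugates, we regard the entries of a word of length $l$ as integer polynomials on $\SL_d(\C)^2\subset\C^{2d^2}$. Their degrees and heights are $O(l)$.

By Theorem~B there are words $w_1,w_2$ whose values at $\xi$ freely generate a free group. So some entry $F$ of $\omega_0(w_1,w_2)-I$ satisfies $F(\xi)\neq0$. Let $V\subset\C^{2d^2+1}$ be the smallest variety defined over $\Q$ that contains the point $(\xi,1/F(\xi))$. It has pure dimension $t$. If $(\zeta,z)\in V$, then $\zeta\in\SL_d(\C)^2$ and $zF(\zeta)=1$. By \eqref{eq:law}, the group generated by $\zeta$ is then not virtually solvable.

Let $W_m\subset F_2$ be the set of words of length at most $k_0m$. Theorem~B now gives
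\begin{equation}\label{eq:growth}
\#\{w(\zeta):w\in W_m\}\ge2^m\qquad\text{for every }(\zeta,z)\in V.
\end{equation}
Suppose that $\{w(p,q):w\in W_m\}$ contains no $e^{-\sigma}$-separated set of $2^m$ elements. We will show that
\begin{equation}\label{eq:claim}
\sigma\ll m^{t+1}.
\end{equation}

Take a maximal $e^{-\sigma}$-separated subset, and represent each of its elements by one word of $W_m$. For each $w\in W_m$ choose such a representative $w^*$ with $\|w(p,q)-w^*(p,q)\|\le e^{-\sigma}$. Let $P_1,\dots,P_s$ be the entries of all the matrices $w-w^*$. Then $s\le e^{O(m)}$, the degrees and heights of the $P_i$ are $O(m)$, and
\begin{equation}\label{eq:small}
|P_i(\xi)|\ll e^{-\sigma}\qquad(1\le i\le s).
\end{equation}
There are fewer than $2^m$ representatives. So by \eqref{eq:growth} the $P_i$ have no common zero on $V$.

Next we choose integer linear combinations $f_1,f_2,\dots$ of the $P_i$ such that
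$$
V_j=V\cap\{f_1=\dots=f_j=0\}
$$
has dimension at most $t-j$. Suppose that $V_j$ has been defined and is not empty. By B\'ezout's inequality the number $\nu$ of its irreducible components is $O(m^t)$. Pick a point on each component. The value of $\sum c_iP_i$ at this point is a nonzero linear form in $(c_i)$. The product of these $\nu$ forms does not vanish on all of $\{0,\dots,\nu\}^s$. A point where it does not vanish defines a suitable $f_{j+1}$.

After at most $t+1$ steps the variety is empty. The $f_j$ have degree and height $O(m)$, and $|f_j(\xi)|\le e^{O(m)-\sigma}$ by \eqref{eq:small}. Evaluating the identity of Theorem~DKS at $(\xi,1/F(\xi))$ gives
$$
1\le|\alpha|\le\exp\big(O(m^{t+1})-\sigma\big),
$$
which is \eqref{eq:claim}.

Given $n$, put $m=\lfloor n/(k_0\max\{\ell(p),\ell(q)\})\rfloor$. Let $\sigma(n)$ be the least integer $\sigma$ such that $\{\gamma:\ell(\gamma)\le n\}$ contains an $e^{-\sigma}$-separated set of $2^m$ elements, and let $E(n)$ be such a set. The upper bound in \eqref{eq:sigma} follows from \eqref{eq:claim}, and the lower bound from a comparison of volumes. By minimality, $E(n)$ has two distinct elements $\gamma,\gamma'$ at distance at most $e^{1-\sigma(n)}$. Then $\gamma_n=\gamma^{-1}\gamma'$ satisfies \eqref{eq:seed}.
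\end{proof}

\section{The bound at every accuracy}\label{sec:all}

The goal here is Theorem~\ref{thm:gen}. The mechanisms in \S\ref{sec:mult} and \S\ref{sec:golf} are those of \cite{Kup}. We need them in a form that can be started from an arbitrary small element, so we give the proofs.

\subsection{Multiplying the depth}\label{sec:mult}

\begin{lemma}\label{lem:mult}
Let $\omega\neq1$ and $r=r(\omega)$. There is a constant $C_\omega$ such that for every $\gamma\in\Gamma$ with $C_\omega\le v(\gamma)<\infty$ there is $\gamma'\in\Gamma$ with
$$
|v(\gamma')-r\,v(\gamma)|\le C_\omega\qquad\text{and}\qquad\ell(\gamma')\le2d|\omega|\,\ell(\gamma).
$$
\end{lemma}

\begin{proof}
The function $\Phi_r(A,g)$ is continuous, and homogeneous in $A$. So we can fix $A_0\in\fg$ of norm $1$, $g_0\in\Gamma$ and $0<\rho_0<1$ such that $\|\Phi_r(A,g_0)\|\gg1$ for $\|A-A_0\|\le\rho_0$.

Let $\delta=\|\gamma-I\|$ be small and put $\tau=2\arcsin(\delta/2)$. Apply Lemma~\ref{lem:stroke} with $h=\gamma$, $y=e^{\tau A_0}$ and a small fixed $\rho$. We obtain an element $p=e^{\tau A}\in\Gamma$ with $\|A-A_0\|\le\rho_0$. Put $\gamma'=\omega(p,g_0pg_0^{-1})$. By \eqref{eq:taylor} we have $\|\gamma'-I\|\asymp\delta^r$. Furthermore,
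$$
\ell(\gamma')\le|\omega|\big((2d-2)\ell(\gamma)+C\big)
$$
for a constant $C$. Only finitely many $\gamma\ne I$ have $2\ell(\gamma)<C$, and they are excluded once $C_\omega$ is large.
\end{proof}

\begin{proposition}\label{prop:amp}
Let $\kappa>\kappa_d$ and $0<\beta<1$. There is a constant $C_1$ with the following property. If $\gamma\in\Gamma$ has finite depth $s\ge C_1$ and $S\ge C_1s$, then there is $h\in\Gamma$ with
$$
(1-\beta)S\le v(h)\le S\qquad\text{and}\qquad\ell(h)\le C_1(S/s)^\kappa\,\ell(\gamma).
$$
\end{proposition}

\begin{proof}
Let $\omega$ be given by Lemma~\ref{lem:word}, and put $r=r(\omega)$. We also use the words $[\sa,\sbb]$ and $[\sa,[\sa,\sbb]]$. Their degrees are $2$ and $3$, because $[A,B]$ and $[A,[A,B]]$ are nonzero for suitable conjugate $A,B\in\mathfrak{su}(2)\subset\fg$. Let $C_0$ be the largest of the three constants of Lemma~\ref{lem:mult}.

As $\log2/\log3$ is irrational, there is $z_0\ge1$ such that for every $z\ge z_0$ the interval
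$$
\big[(1-2\beta/3)z,\ (1-\beta/3)z\big]
$$
contains an integer $2^j3^k$. Choose $i\ge0$ so that $z=S/(r^is)\in[z_0,rz_0)$, and take the corresponding $j,k$. They are bounded. Starting from $\gamma$, apply Lemma~\ref{lem:mult} $j$ times with $[\sa,\sbb]$, then $k$ times with $[\sa,[\sa,\sbb]]$, and then $i$ times with $\omega$. Call the result $h$.

After steps with degrees $r_1,\dots,r_l\ge2$ the depth is $r_1\cdots r_l(s+\vartheta)$, where
$$
|\vartheta|\le C_0\big(\tfrac12+\tfrac14+\cdots\big)=C_0 .
$$
If $s\ge3C_0/\beta$, this shows that the lemma applies at every step and that $(1-\beta)S\le v(h)\le S$. Finally,
$$
\ell(h)\ll(2d|\omega|)^i\ell(\gamma)\le r^{i\kappa}\ell(\gamma)\le(S/s)^\kappa\ell(\gamma).\qedhere
$$
\end{proof}

\subsection{The cost function}\label{sec:cost}

Fix $\kappa>\kappa_d$ and $0<\beta<1$, and let $t=t(\Gamma)$. We apply Proposition~\ref{prop:amp} to all the elements $\gamma_n$ of Proposition~\ref{prop:sep}, and record the outcome on a logarithmic scale.

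For real $a\ge a_0$ put
$$
b(a)=\log\sigma(\lceil e^a\rceil)+C_2.
$$
We take $a_0>0$ so large that $v(\gamma_n)\ge C_1$ for $n\ge e^{a_0}$. We take $C_2\ge\max\{0,\log C_1\}$ so large that, by \eqref{eq:sigma},
\begin{equation}\label{eq:b}
a\le b(a)\le(t+1)a+C_3\qquad(a\ge a_0)
\end{equation}
with a constant $C_3$. For $u\ge u_1:=b(a_0)$ define
$$
c(u)=\inf\big\{a+\kappa(u-b(a)):\ a\ge a_0,\ b(a)\le u\big\}.
$$
Arguments of $c$ are always understood to be at least $u_1$. The definition gives at once
\begin{align}
c(u)&\le a+\kappa(u-b(a))&&(u\ge b(a)),\label{eq:c1}\\
c(u+y)&\le c(u)+\kappa y&&(y\ge0).\label{eq:c2}
\end{align}

\begin{lemma}\label{lem:cost}
For every $u\ge u_1$ there is $h\in\Gamma$ with $(1-\beta)e^u\le v(h)\le e^u$ and $\ell(h)\ll e^{c(u)}$. Furthermore,
\begin{equation}\label{eq:c3}
c(u)\le\frac{1+t\kappa}{1+t}\,u+O(1).
\end{equation}
\end{lemma}

\begin{proof}
Choose $a$ that attains the infimum to within $1$. Apply Proposition~\ref{prop:amp} with $\gamma=\gamma_n$, $n=\lceil e^a\rceil$ and $S=e^u$. In view of \eqref{eq:seed}, this gives the first assertion.

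For the second we may suppose $u$ large, by \eqref{eq:c2}. Take $a=(u-C_3)/(t+1)$. Then $a\le b(a)\le u$ by \eqref{eq:b}. So \eqref{eq:c1} gives $c(u)\le\kappa u-(\kappa-1)a$, which is \eqref{eq:c3}.
\end{proof}

\subsection{From small elements to approximation}\label{sec:golf}

\begin{proposition}\label{prop:golf}
Let $\lambda>1$ and $T_0\ge1$, and let $0<\beta\le1/4$ be so small that
\begin{equation}\label{eq:beta1}
4d(3\beta)^\lambda\le\beta/2.
\end{equation}
Let $B,S\ge1$. Suppose that for every $T\in[T_0,S]$ there is $h\in\Gamma$ with $(1-\beta)T\le v(h)\le T$ and $\ell(h)\le BT^\lambda$. Then $N(S)\ll BS^\lambda$, with a constant independent of $B$ and $S$.
\end{proposition}

\begin{proof}
Let $T_1\ge\max\{T_0,1/\beta\}$ be a large constant, and let $T_1\le T\le S$. Given $g\in G$, choose $\gamma$ with $\ell(\gamma)\le N(T)$ and $\|g-\gamma\|\le e^{-T}$. Apply Lemma~\ref{lem:stroke} with the given $h$, with $y=g\gamma^{-1}$ and with $\rho=e^{-3\beta T}$. The resulting error is $O(e^{-(1+2\beta)T})$, which is at most $e^{-(1+\beta)T}$. Therefore
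$$
N((1+\beta)T)\le N(T)+2dBT^\lambda+4dN(3\beta T).
$$
Choose a constant $A\ge4d/\beta$ with $N((1+\beta)T_1)\le A$. The bound $N(T)\le ABT^\lambda$ then holds for $1\le T\le(1+\beta)T_1$. If it holds at $T$ and at $3\beta T$, where $T_1\le T\le S$, then by \eqref{eq:beta1}
$$
N((1+\beta)T)\le ABT^\lambda\big(1+\tfrac\beta2+\tfrac\beta2\big)\le AB((1+\beta)T)^\lambda.
$$
By induction the bound holds on all of $[1,S]$.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:gen}}

The bound on $t$ is Lemma~\ref{lem:trdeg}. Let $\lambda>(1+t\kappa_d)/(1+t)$, so that in particular $\lambda>1$. Choose $\kappa>\kappa_d$ with $(1+t\kappa)/(1+t)\le\lambda$, and then $\beta\le1/4$ satisfying \eqref{eq:beta1}. By Lemma~\ref{lem:cost}, the hypothesis of Proposition~\ref{prop:golf} holds for every $S$, with $T_0=e^{u_1}$ and a constant $B$. Hence $N(S)\ll S^\lambda$. \qed

\section{Covering a ball: the case \texorpdfstring{$d=2$}{d=2}}\label{sec:cover}

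In Proposition~\ref{prop:golf}, a loss $B$ suffered at one scale is inherited by all later scales. The aim of this section is to remove such a loss by making a fresh start from a separated set.

From now on $d=2$. We identify $G$ with the unit sphere in the quaternions $\bbH$. Then $\|\cdot\|$ is the Euclidean norm, $g^{-1}=\bar g$, and conjugation by $G$ realises all rotations of $\im\bbH$. We will use the identity
\begin{equation}\label{eq:cross}
pq-qp=2\,\im p\times\im q\qquad(p,q\in\bbH).
\end{equation}
For $p,p'\in G$ the vector $p'-p$ is orthogonal to $p+p'$. Consequently
\begin{equation}\label{eq:real}
|\re(p'-p)|\le\theta\|p'-p\|\qquad\text{if }\|p-1\|\le\theta\text{ and }\|p'-1\|\le\theta.
\end{equation}

\subsection{Elements of prescribed depth}

For $T\ge1$ let $H(T)$ be the least length of an element $h\in\Gamma$ with $|v(h)-T|\le1$. By density, $H$ is bounded on bounded sets.

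\begin{lemma}\label{lem:exact}
Let $\eta>0$ and $T_0\ge1$, and let $0<\beta\le1/4$ be so small that
\begin{equation}\label{eq:beta2}
(2\beta)^\eta\le1/4.
\end{equation}
Let $\Lambda,S\ge1$. Suppose that for every $T\in[T_0,S]$ there is $h\in\Gamma$ with $(1-\beta)T\le v(h)\le T$ and $\ell(h)\le\Lambda$. Then $H(T)\ll\Lambda T^\eta$ for $1\le T\le S$, with a constant independent of $\Lambda$ and $S$.
\end{lemma}

\begin{proof}
Let $\max\{T_0+2,1/\beta\}\le T\le S$. Take the element $h_1$ given by the hypothesis at $T-2$, and put $T'=T-v(h_1)-1$. Then $1\le T'\le2\beta T$. Take $h_2$ of length $H(T')$ with $|v(h_2)-T'|\le1$. The number $\vartheta=T-v(h_1)-v(h_2)$ lies in $[0,2]$.

Both depths are non-negative, so $\|\im h_i\|/\|h_i-1\|\in[\sqrt3/2,1]$. Let $g\in G$, and let $\phi$ be the angle between $\im h_1$ and $g(\im h_2)g^{-1}$. By \eqref{eq:cross}, the commutator $h=[h_1,gh_2g^{-1}]$ satisfies
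$$
\|h-1\|=\mu\,e^{\vartheta-T}\sin\phi\qquad\text{with }\tfrac32\le\mu\le2.
$$
Choosing $g$ in a fixed and sufficiently dense finite subset of $\Gamma$, we can arrange that $0.4\le e^\vartheta\sin\phi\le0.6$. Then $|v(h)-T|\le1$, and so
$$
H(T)\le2\Lambda+2H(T')+O(1).
$$
By \eqref{eq:beta2} we have $2(T')^\eta\le\frac12T^\eta$. Since $T'\le T/2$, the lemma follows by induction.
\end{proof}

\subsection{A switching lemma}

We next find, inside any separated set, many scales at which one may choose whether or not to move in a fixed direction. These scales do not depend on the earlier choices. The lemma is a metric relative of the Sauer--Shelah type lemma for trees of Pach, Solymosi and Tardos \cite{PST}.

\begin{lemma}\label{lem:switch}
Let $0<\theta<1$ and let $\sigma\ge2$ be an integer. Let $E\subset G$ be an $e^{-\sigma}$-separated set of diameter at most $1$ with $\#E\ge2$. Then there are $w\in\bbH$ with $\|w\|\le1$, a set $D\subset\{0,\dots,\sigma-1\}$ with
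$$
\#D\gg_\theta\frac{\log\#E}{\log\sigma},
$$
and non-empty sets $E_0\subset E_1\subset\dots\subset E_\sigma=E$ with the following property. For all $s\in D$ and $p\in E_s$ there is $p'\in E_{s+1}$ such that
\begin{equation}\label{eq:switch}
e^{-s-1}<\|p'-p\|\le e^{-s}\qquad\text{and}\qquad\|e^s(p'-p)-w\|\le\theta.
\end{equation}
\end{lemma}

\begin{proof}
Fix a finite $\theta$-dense subset $U$ of the unit ball of $\bbH$. We construct successively finer partitions $\cP_\sigma=\{E\},\cP_{\sigma-1},\dots,\cP_0$ of $E$ such that every class of $\cP_s$ is $e^{-s}$-separated.

Let $X$ be a class of $\cP_{s+1}$. Join two distinct points of $X$ when their distance is at most $e^{-s}$. As $X$ is $e^{-s-1}$-separated, the degrees in this graph are bounded by an absolute constant. So the graph has a proper colouring with boundedly many colours.

Give each isolated point the label $0$. For any other point $p$, choose a neighbour $p'$ and an element $w\in U$ within $\theta$ of $e^s(p'-p)$, and label $p$ by its colour together with $w$. Splitting every $X$ according to the labels defines $\cP_s$. Points with the same label are not adjacent, so the new classes are $e^{-s}$-separated.

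The classes of $\cP_0$ are single points. Hence a point of $E$ is determined by its sequence of $\sigma$ labels. If $C=C(\theta)$ is the number of possible labels, there are at most $(C\sigma+1)^k$ sequences with at most $k$ nonzero entries. So some point has at least $\log\#E/\log(C\sigma+1)$ nonzero labels.

One and the same $w$ occurs in a proportion at least $1/\#U$ of these labels. Let $D$ be the set of the corresponding $s$, and let $E_s$ be the class of this point in $\cP_s$. All points of $E_s$ received the same label at step $s$, and their neighbours lie in $E_{s+1}$. This gives \eqref{eq:switch}.
\end{proof}

\subsection{The covering estimate}

\begin{proposition}\label{prop:cover}
There is a constant $C_4$, depending only on $\cA$, with the following property. Let $\sigma,S$ be integers with $C_4\le\sigma\le S\le\sigma^3$, and let $E\subset\Gamma$ be $e^{-\sigma}$-separated with $\#E\ge C_4$. Suppose that
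$$
\ell(p)\le\Lambda\quad(p\in E)\qquad\text{and}\qquad H(T)\le\Lambda\quad(\sigma\le T\le4S).
$$
Then every $y\in G$ with $\|y-1\|\le e^{-3\sigma}$ lies within $e^{-3S}$ of some $\gamma\in\Gamma$ with
$$
\ell(\gamma)\le C_4\,\frac{\Lambda\,S(\log S)^2}{\log\#E}\,.
$$
\end{proposition}

\begin{proof}
Let $\theta>0$ be a sufficiently small absolute constant. The constants in the terms $O(\theta)$ below are absolute. Fix a finite $\theta$-dense set $\Sigma\subset\Gamma$.

\smallskip
\noindent\textbf{Step 1: one switch.}
If $C_4$ is large, $E$ has a subset of diameter at most $\theta$ with at least $(\#E)^{1/2}$ elements. Multiply this subset by the inverse of one of its elements, and call the result $E$ again. Its elements have length at most $2\Lambda$ and lie within $\theta$ of $1$.

Apply Lemma~\ref{lem:switch}, and put $E_s=E_0$ for $s<0$ and $E_s=E$ for $s>\sigma$. By \eqref{eq:switch} and \eqref{eq:real} we have $|\re w|\le2\theta$ and $0.3\le\|\im w\|\le1$. Fix a unit vector $e_0\in\im\bbH$ orthogonal to $\im w$, and put
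$$
f=2\,\im w\times e_0,\qquad\text{so that}\qquad0.6\le\|f\|\le2 .
$$
For each integer $T\in[\sigma,4S]$ take an element of length $H(T)$ whose depth is within $1$ of $T$. Conjugating it by a suitable element of $\Sigma$, we get $h_T\in\Gamma$ with
$$
h_T=1+\delta_T(e_0+O(\theta)),\qquad\delta_T=\|h_T-1\|\in[e^{-T-1},e^{-T+1}],\qquad\ell(h_T)\ll\Lambda .
$$
Let $s,p,p'$ be as in \eqref{eq:switch}. Write $z=p'-p$ and $x=h_T-1$. Then $z=e^{-s}(\im w+O(\theta))$ and $\|z\|\le\theta$. Using \eqref{eq:cross} we find
\begin{equation}\label{eq:oneswitch}
p'h_T(p')^{-1}-ph_Tp^{-1}=zx\bar p+px\bar z+zx\bar z=\delta_Te^{-s}\big(f+O(\theta)\big).
\end{equation}

\smallskip
\noindent\textbf{Step 2: the product.}
There is a set $\cT$ of integers in $[\sigma,4S]$ such that
\begin{equation}\label{eq:shifts}
\cT+D\supset\Z\cap[3\sigma,3S+2]\qquad\text{and}\qquad\#\cT\ll\frac{S\log S}{\#D}\,.
\end{equation}
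Indeed, choose $\lceil4S\log(4S)/\#D\rceil$ integers in $[\sigma,4S]$ independently and uniformly at random. A given integer in $[3\sigma,3S+2]$ is missed by $\cT+D$ with probability at most $1/(4S)$, and there are fewer than $4S$ such integers.

Let $\cI=\cT\times\Sigma\times\{1,\dots,150\}$, with a fixed ordering. Write $T_i$ and $g_i$ for the first two coordinates of $i\in\cI$. To a family $(p_i)_{i\in\cI}$ of elements of $E$ we attach the product
$$
P=\prod_{i\in\cI}g_i\,p_ih_{T_i}p_i^{-1}\,g_i^{-1}.
$$
We have $\#\cI\ll S\le\sigma^3$, and every factor is within $e^{1-\sigma}$ of $1$. So all partial products are within $\theta$ of $1$.

Suppose that $s\in D$ and $p_i\in E_s$, and replace $p_i$ by the element $p_i'\in E_{s+1}$ given by Lemma~\ref{lem:switch}. By \eqref{eq:oneswitch}, this adds to $P$ the quaternion
\begin{equation}\label{eq:effect}
\delta_{T_i}e^{-s}\big(g_ifg_i^{-1}+O(\theta)\big).
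\end{equation}

\smallskip
\noindent\textbf{Step 3: descent.}
Start with all $p_i$ in $E_0$, and let $P_0$ be the corresponding product. We claim that for every integer $k\in[3\sigma,3S]$ there is a family with
\begin{equation}\label{eq:stage}
\|yP_0-P\|\le e^{-k}\qquad\text{and}\qquad p_i\in E_{k+3-T_i}\quad(i\in\cI).
\end{equation}
For $k=3\sigma$ the initial family will do. Suppose that \eqref{eq:stage} holds for some $k<3S$. By \eqref{eq:shifts} we can write $k+3=T+s$ with $T\in\cT$ and $s\in D$.

As long as $\rho=\|yP_0-P\|$ exceeds $e^{-k-1}$, we do the following. By \eqref{eq:real},
$$
yP_0-P=\rho\,(\nu+O(\theta))
$$
for a unit vector $\nu\in\im\bbH$. Choose $g\in\Sigma$ with $gfg^{-1}=\|f\|\nu+O(\theta)$. Choose an index $i=(T,g,j)$ not yet used for this $k$, and replace $p_i\in E_s$ by $p_i'$. By \eqref{eq:effect} this adds $\mu(\nu+O(\theta))$ to $P$, where
$$
0.6\,e^{-k-4}\le\mu\le2e^{-k-2}<\rho .
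$$
The new distance is at most $\rho-\mu+O(\theta e^{-k})$, which is at most $\rho-e^{-k-5}$ since $\theta$ is small.

Hence the distance falls to $e^{-k-1}$ or below after at most $e^5<150$ replacements. In particular, an unused index is always available. The sets $E_s$ are nested, so the second condition in \eqref{eq:stage} now holds for $k+1$ as well. This proves the claim.

For $k=3S$ the element $\gamma=PP_0^{-1}$ is within $e^{-3S}$ of $y$, and $\ell(\gamma)\ll\Lambda\,\#\cT$. It remains to use \eqref{eq:shifts} and the lower bound for $\#D$.
\end{proof}

\section{Exponent one}\label{sec:one}

We now prove Theorem~\ref{thm:one}. In view of \eqref{eq:volume}, it is enough to fix $0<\eta<1$ and show that
\begin{equation}\label{eq:goal}
N(S)\ll S^{1+4\eta}\qquad\text{for arbitrarily large }S.
\end{equation}

\subsection{Choice of parameters}

By Theorem~EY we can fix $\kappa$ with
$$
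\kappa_2<\kappa<4/3 .
$$
Fix $\beta\le1/4$ satisfying \eqref{eq:beta1} with $\lambda=1+\eta$, and also \eqref{eq:beta2}. Let $b$ and $c$ be the functions of \S\ref{sec:cost}. Since $t(\Gamma)\le2$, the bounds \eqref{eq:b} and \eqref{eq:c3} give
\begin{equation}\label{eq:two}
a\le b(a)\le3a+C_3\qquad\text{and}\qquad c(u)-u\le\tfrac23(\kappa-1)u+O(1).
\end{equation}
If $c(u)-u$ is bounded above, then Lemma~\ref{lem:cost} and Proposition~\ref{prop:golf} give $N(S)\ll S^{1+\eta}$ for all $S\ge1$, and we are done. So we assume that
\begin{equation}\label{eq:unbounded}
\sup_u\,(c(u)-u)=\infty .
\end{equation}

\begin{definition}
A pair $(a,R)$ with $R\ge a\ge a_0$ and $R\ge u_1$ is \emph{admissible} if
\begin{equation}\label{eq:adm}
c(u)\le a\qquad\text{and}\qquad c(u)-u\le R-a\qquad\text{for all }u\le R.
\end{equation}
\end{definition}

The first inequality says that words of length about $e^a$ reach every depth up to $e^R$. The second says that the gain $e^{R-a}$ is at least as large as every earlier loss.

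\subsection{Finding a good scale}

\begin{lemma}\label{lem:start}
There are admissible pairs with $a$ arbitrarily large.
\end{lemma}

\begin{proof}
By \eqref{eq:two} and \eqref{eq:unbounded} there are arbitrarily large $M$ and $u_0$ such that
$$
c(u)-u\le M\quad(u\le u_0)\qquad\text{and}\qquad c(u_0)-u_0>M-1.
$$
Put $a_*=u_0-(M-2)/(\kappa-1)$. By \eqref{eq:two} we have $a_*\ge u_0/3-O(1)\ge a_0$. If $b(a_*)\le u_0$, then \eqref{eq:c1} and $b(a_*)\ge a_*$ would give
$$
c(u_0)\le a_*+\kappa(u_0-a_*)=u_0+M-2,
$$
which is false. So $\Delta=b(a_*)-u_0$ is positive. Define
$$
a=u_0+M+\kappa\Delta,\qquad R=b(a_*)+\frac{a-a_*}{\kappa}\,.
$$
Since $\kappa<4/3$, for $M\ge6$ we have
\begin{equation}\label{eq:gain}
R-a=(2-\kappa)\Delta+\frac{M-2/\kappa}{\kappa-1}-M\ \ge\ (\kappa-1)\Delta+M.
\end{equation}
For $u\le b(a_*)$, the choice of $u_0$ and \eqref{eq:c2} give $c(u)\le a$ and $c(u)-u\le M+(\kappa-1)\Delta$. For $b(a_*)\le u\le R$, inequality \eqref{eq:c1} gives $c(u)\le a-\kappa(R-u)$, so that $c(u)\le a$ and $c(u)-u\le a-R\le0$. Together with \eqref{eq:gain}, this shows that $(a,R)$ is admissible.
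\end{proof}

\begin{proposition}\label{prop:good}
There are admissible pairs $(a,R)$ with $b(a)\le R+1$ and $a$ arbitrarily large.
\end{proposition}

\begin{proof}
Let $(a,R)$ be admissible, and suppose that $\Delta=b(a)-R>1$. Put
$$
a'=a+\kappa\Delta,\qquad R'=R+2\Delta .
$$
For $R\le u\le b(a)$ we have $c(u)\le a+\kappa(u-R)$ by \eqref{eq:c2}. For $b(a)\le u\le R'$ we have $c(u)\le a+\kappa(u-b(a))$ by \eqref{eq:c1}. Therefore
\begin{equation}\label{eq:step}
c(u)\le a'\qquad\text{and}\qquad c(u)-u\le a-R+(\kappa-1)\Delta\qquad(R\le u\le R').
\end{equation}
The number $R'-a'=R-a+(2-\kappa)\Delta$ is at least $R-a$ and at least $(\kappa-1)\Delta$. Hence $(a',R')$ is admissible.

Start from a pair given by Lemma~\ref{lem:start}, and repeat this step as long as $b(a)>R+1$. Suppose that the process never stops. Then $a$ and $R$ tend to infinity, while $\kappa R-2a$ stays constant. By \eqref{eq:two},
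$$
a-R+(\kappa-1)\Delta\le(3\kappa-2)a-\kappa R+O(1)=(3\kappa-4)a+O(1),
$$
where the last constant depends on the starting pair. Since $\kappa<4/3$, this is negative from some step on. By \eqref{eq:step}, $c(u)-u$ is then bounded above, contrary to \eqref{eq:unbounded}. So the process stops, and it stops at a pair of the required kind.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:one}}

Let $(a,R)$ be given by Proposition~\ref{prop:good}, with $a$ large. No constant below depends on this pair. Put
$$
n=\lceil e^a\rceil,\qquad J=\lceil1/\eta\rceil,\qquad K=\big\lceil4e^{(R-a)/J}\big\rceil,
$$
$$
\sigma_j=K^j\lceil e^{R+1}\rceil\quad(0\le j\le J),\qquad S=\sigma_J .
$$
Then
\begin{equation}\label{eq:sizes}
K^J\asymp e^{R-a},\qquad S\asymp e^{R-a}\sigma_0,\qquad K\ll S^\eta,\qquad4\sigma_j\le\sigma_{j+1}\le\sigma_j^3 .
\end{equation}

\smallskip
\noindent\textbf{The coarse range.}
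By \eqref{eq:adm} and \eqref{eq:c2} we have $c(u)-u\le R-a+O(1)$ for $u\le\log(3\sigma_0)$. By Lemma~\ref{lem:cost}, we may therefore apply Proposition~\ref{prop:golf} with $\lambda=1+\eta$ and $B\asymp e^{R-a}$. This gives
\begin{equation}\label{eq:coarse}
N(3\sigma_0)\ll e^{R-a}\sigma_0^{1+\eta}\ll S^{1+\eta}.
\end{equation}

\smallskip
\noindent\textbf{The fine range.}
Let $1\le j\le J$. By \eqref{eq:adm} and \eqref{eq:c2} we have $e^{c(u)}\ll nK^{\kappa j}$ for $u\le\log(4\sigma_j)$. Lemmas~\ref{lem:cost} and~\ref{lem:exact} then give
\begin{equation}\label{eq:H}
H(T)\ll S^\eta\,nK^{\kappa j}\ll S^\eta\sigma_j\qquad(1\le T\le4\sigma_j).
\end{equation}
The second inequality holds because $K^{(\kappa-1)j}\le K^J\ll e^{R-a}$.

Let $N_j$ be the least integer such that every $y\in G$ with $\|y-1\|\le e^{-3\sigma_{j-1}}$ lies within $e^{-3\sigma_j}$ of an element of $\Gamma$ of length at most $N_j$.

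Since $b(a)\le R+1$, we have $\sigma(n)\le\sigma_0$. So the set $E(n)$ of Proposition~\ref{prop:sep} is $e^{-\sigma_0}$-separated. Its elements have length at most $n$, and $\log\#E(n)\gg n$. Apply Proposition~\ref{prop:cover} to this set, with $(\sigma_0,\sigma_1)$ in place of $(\sigma,S)$. Using the first bound in \eqref{eq:H}, we obtain
\begin{equation}\label{eq:first}
\frac{N_1}{\sigma_1}\ll S^\eta K^2(\log S)^2 .
\end{equation}

Now let $1\le j<J$. The ball of radius $e^{-3\sigma_{j-1}}$ about $1$ in $G$ contains a $3e^{-\sigma_j}$-separated set with $\gg e^{\sigma_j-3\sigma_{j-1}}\ge e^{\sigma_j/4}$ points. Approximating these points, we get an $e^{-\sigma_j}$-separated set $E\subset\Gamma$ with $\log\#E\gg\sigma_j$, whose elements have length at most $N_j$. Apply Proposition~\ref{prop:cover} with $(\sigma_j,\sigma_{j+1})$ in place of $(\sigma,S)$. Using the second bound in \eqref{eq:H}, we obtain
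\begin{equation}\label{eq:next}
\frac{N_{j+1}}{\sigma_{j+1}}\ll\Big(\frac{N_j}{\sigma_j}+S^\eta K\Big)(\log S)^2 .
\end{equation}
As $J$ is fixed, \eqref{eq:first}, \eqref{eq:next} and \eqref{eq:sizes} yield
\begin{equation}\label{eq:fine}
N_j\ll\sigma_jS^\eta K^2(\log S)^{2J}\ll S^{1+4\eta}\qquad(1\le j\le J).
\end{equation}

\smallskip
Finally, approximate any $g\in G$ to within $e^{-3\sigma_0}$, and then correct the error $J$ times. By \eqref{eq:coarse} and \eqref{eq:fine},
$$
N(S)\le N(3S)\le N(3\sigma_0)+N_1+\dots+N_J\ll S^{1+4\eta}.
$$
Since $S\ge e^a$ can be arbitrarily large, this proves \eqref{eq:goal}, and with it Theorem~\ref{thm:one}. \qed

\end{document}
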